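\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\p}{\mathsf p}
\newcommand{\h}{\mathsf h}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fC}{\widehat{\mathcal C}}
\newcommand{\db}{\partial_{\bar t}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\title{Beltrami problem in arbitrary dimension:\\ smooth normal forms at singular points}
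\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Pseudo-Riemannian metrics $g$ and $\bar g$ on an $n$-dimensional manifold $M$ are \emph{geodesically equivalent} when each geodesic of $g$, suitably reparametrised, is a geodesic of $\bar g$. Beltrami \cite{Bel} asked for a local description of all such pairs. The answer is governed by the operator
$$L=\Bigl|\frac{\det\bar g}{\det g}\Bigr|^{\frac1{n+1}}\bar g^{-1}g .$$
A point is \emph{generic} if the Jordan type of $L$ is constant around it, and \emph{singular} otherwise.

Generic points are understood. The Riemannian case goes back to Dini \cite{Dini} and Levi-Civita \cite{LC}. Indefinite metrics were treated in \cite{BMP} for $n=2$, and by Bolsinov and Matveev \cite{BM} for all $n$, the case $\nabla L=0$ being due to Boubel \cite{Bou}.

Singular points of Riemannian surfaces were described in \cite{Kol,BMF}. Akpan and Bolsinov \cite{AB} recently obtained the normal forms for indefinite metrics, assuming that $n=2$ and that the metrics are real analytic. Their list is studied further in \cite{A1,A2}. Smooth surfaces with at least two projective vector fields are classified in \cite{MMS}. In higher dimensions, Bolsinov, Konyaev and Matveev \cite{BKM5} describe the metrics belonging to an analytic $\gl$-regular operator $L$, that is, one with a single Jordan block for each eigenvalue. They point out that general singular points remain an open problem.

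We remove both assumptions of \cite{AB}. Our normal forms hold for $C^\infty$ metrics of any dimension and signature near any point. Nothing is assumed about the Jordan blocks, the reality of the eigenvalues, or the order to which they collide.

\begin{center}
\footnotesize
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l}
 & $n=2$ & arbitrary $n$\\ \hline
\textbf{Generic} & \cite{Dini,BMP} & \cite{LC,BM,Bou}\\ \hline
\textbf{Singular} & Riemannian: \cite{Kol,BMF} & analytic and $\gl$-regular: \cite{BKM5}\\
 & indefinite and analytic: \cite{AB} & smooth, unrestricted: Theorems \ref{t2} and \ref{t3}
\end{tabular}
\end{center}

We use $g$ to raise and lower indices, and write $a\odot b=a\otimes b+b\otimes a$. The problem has the following standard reformulation \cite{BM0,BM}.

\medskip
{\bf Fact.} Let $L$ be self-adjoint and invertible. The metrics $g$ and $\bar g=|\det L|^{-1}gL^{-1}$ are geodesically equivalent if and only if
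\begin{equation}\label{comp}
\nabla_\xi L=\Lambda\odot\xi\quad\text{for all }\xi,\qquad \Lambda=\tfrac12\operatorname{grad}\tr L .
\end{equation}
In that case $L$ is a Nijenhuis operator.

\medskip
We call $(g,L)$ \emph{compatible} if $L$ is self-adjoint and \eqref{comp} holds. A constant may be added to $L$, so we do not require invertibility. The essential case is that of a point $\p$ at which $L$ is nilpotent. We prove that near such a point
$$g=\pm\Res\frac{Y^*\h}{u},\qquad gL=\pm\Res\frac{t\,Y^*\h}{u},\qquad \h=\sum_{j=1}^k t^{-j}h_j+t^{-k}\Phi^{-1}.$$
Here $Y(t)$ is a vector of polynomials whose coefficients are the coordinates on $M$, the $h_j$ are free smooth tensors, and $u$ is the unit in the Weierstrass factorisation of $\det\Phi$. The matrix $\Phi$ is either absent, or a scalar function of two variables, or a diagonal matrix plus an explicit matrix of rank one. Conversely, all these formulas give compatible pairs (Theorem \ref{t1}).

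The idea is that $(g,L)$ is determined by the poles of $g(t-L)^{-1}$. We may therefore discard terms without poles, and this leaves room for changes of variables that depend on $t$. Two difficulties belong to the smooth setting. Non-real eigenvalues force holomorphicity on a region that can approach the real axis in a very irregular way, and Taylor series do not determine the pair. They are dealt with in Sections \ref{s3} and \ref{s4}.

Several tools come from earlier work. The terms $t^{-j}h_j$ extend Boubel's description \cite{Bou}, and different eigenvalues are glued as in \cite{BMs}. Section \ref{s3} uses the twistor view of Veronese webs \cite{Zak} and the construction of eigenfunctions of vector fields from the Beltrami equation \cite{GS}. The connection in Section \ref{s4} is a variant of the projective tractor connection \cite{EM,GM}, which was applied to degenerate solutions in \cite{FG}. The pointwise fact that $\nabla\Lambda$ is a polynomial in $L$ comes from \cite{BKiM}.

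All objects below are germs at $\p$, and are $C^\infty$ unless stated otherwise.

\section{Admissible models}\label{s2}

Let $t$ be a complex parameter. The operators $\dd$ and $\nabla$ act along $M$ only. Among the germs at $(0,\p)$ of smooth functions on $\C\times M$ with $F(\bar t,x)=\overline{F(t,x)}$, we distinguish
$$\cF=\{F\text{ flat on }t=0\},\qquad \cC=\{F:\db F\in\cF\},\qquad \cO=\{F:\db F=0\}.$$
Flat means vanishing to infinite order, so $t\cF=\cF$. Objects with coefficients in $\cC$ are called \emph{regular}, and $a\equiv b$ means that $a-b$ is regular. By Borel's lemma, $\fC=\cC/\cF$ is the ring of formal series in $t$ whose coefficients are smooth on a common neighbourhood of $\p$. The same lemma gives every smooth function of real variables an \emph{almost analytic} extension, whose $\bar\partial$ is flat on the real subspace. We always choose it to commute with conjugation.

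\begin{Lemma}\label{div}
{\rm(a)} Let $\chi\in\cO$ be a monic polynomial in $t$ with $\chi(t,\p)=t^n$. If $\db F\in\chi\cF$, then $F=\chi Q+R$ with a unique $Q\in\cC$ and a unique polynomial $R\in\cO$ of degree less than $n$.

{\rm(b)} If $\db\Delta\in\Delta\cF$ and $\Delta(t,\p)$ has a zero of order $n$, then $\Delta=u\chi$ with $\chi$ as in {\rm(a)} and $u$ a unit of $\cC$.
\end{Lemma}

\begin{proof}
Solve $\db Q_0=\db F/\chi$, respectively $\db Q_0=\db\Delta/\Delta$, by the Cauchy transform. Then apply the Weierstrass theorems with smooth parameters to $F-\chi Q_0\in\cO$, respectively $e^{-Q_0}\Delta\in\cO$. Uniqueness holds because a non-zero fraction $R/\chi$ has a pole.
\end{proof}

We call $R/\chi$ the \emph{principal part} of $F/\chi$, and write $\Res(F/\chi)$ for the sum of its residues in $t$.

A model is built from three ingredients.

\medskip
\emph{The core} is a symmetric $r\times r$ matrix $\Phi$ depending on $t$ and $y_1,\dots,y_r$. It vanishes at the origin, $D=\det\Phi$ has finite order in $t$ at $y=0$, and it is of one of the following types.
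\begin{itemize}
\item[(0)] $r=0$ and $D=1$.
\item[(I)] $r=1$ and $\Phi=\phi(t,y)$. Here $\phi$ is smooth on $\C^2$, commutes with conjugation, and satisfies
\begin{equation}\label{CR}
\bar\partial\phi=\phi^2\vartheta\quad\text{on some wedge }|\im y|\le\mathrm{const}\cdot|\im t|,
\end{equation}
where the constant is positive and $\vartheta$ is a smooth form that is flat on $\R^2$.
\item[(II)] $r\ge2$ and
$$\Phi=\diag(\pm t^{l_1},\dots,\pm t^{l_{r-1}},f)+\epsilon zz^\top,\qquad z=y+c(t).$$
Here $\epsilon=\pm1$, $l_i\ge0$, $c$ is a vector of real polynomials, and $f$ has a prescribed Taylor series $f_\infty\in\R[[t]]$. The function $f$ itself is specified in \eqref{f} below.
\end{itemize}

\emph{The tower} consists of integers $d=d_1\ge\dots\ge d_k\ge d_{k+1}=r$, where $k\ge0$, and of smooth symmetric $2$-tensors $h_j$ on $\R^{d_j}(y_1,\dots,y_{d_j})$, $1\le j\le k$. They are arbitrary, except that
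\begin{equation}\label{nd}
\text{the block of }h_j(0)\text{ with indices in }(d_{j+1},d_j]\text{ is non-degenerate.}
\end{equation}
With $k_i=\max\{j:d_j\ge i\}$ for $r<i\le d$, put
$$\h=\sum_{j=1}^kt^{-j}h_j+t^{-k}\Phi^{-1},\qquad \Psi=t^k\Phi\oplus\diag(t^{k_{r+1}},\dots,t^{k_d}),\qquad\Delta=\det\Psi,$$
where $\Phi^{-1}$ is read as a quadratic form in $\dd y_1,\dots,\dd y_r$.

\emph{The coordinates.} Column operations over $\R[[t]]$ make $\Psi|_{y=0}$ triangular, with diagonal $t^{n_1},\dots,t^{n_d}$. Let $n=\sum n_i$, $M=\R^n(x_{ij})$, $\p=0$, and
\begin{equation}\label{Y}
Y_i=x_{i0}+x_{i1}t+\dots+x_{i,n_i-1}t^{n_i-1},\qquad i=1,\dots,d.
\end{equation}
We substitute $y=Y$ in all the objects above, extending the coefficients of $h_j$ almost analytically. In $Y^*\h$ we also substitute $\dd y=\dd Y$. In type (II), $f\in\cC$ is required to satisfy
\begin{equation}\label{f}
\db f\in D^2\cF,\qquad \dd f\in D^2\cF\,\langle\Phi^{-1}\dd Y,\dd x\rangle .
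\end{equation}
The brackets denote the $\cC$-module spanned by the components, and $\Phi^{-1}$ acts on the first $r$ components of $\dd Y$.

\begin{Remark}\label{r1}
Conditions \eqref{CR} and \eqref{f} concern only the behaviour along $\{D=0\}$ and the real axis. They hold for every analytic $\phi(t,y)$ and every analytic $f(t)$.

Condition \eqref{CR} also holds for the almost analytic extension of any smooth real $\phi$ such that $\phi(t,x_0+tx_1)$ is a unit times a monic polynomial with real roots. Indeed, $|\phi|$ is then bounded below on a wedge by a power of $|\im t|$.

Condition \eqref{f} gives $\dd f=0$ on $\{x:D(t,x)=0\}$. By Sard's theorem, $f$ is constant on each component of this set. Thus $f$ is a function of $t$ on each sheet of the spectrum. The sheets may carry different functions with the same Taylor series, and Section \ref{s6} shows that this does happen.
\end{Remark}

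For any $Y\in\cO^d$ with $Y(t,\p)=0$, the point $(t,Y_1)$ lies in the wedge, and $\db\Phi\in D^2\cF$ after the substitution. Hence $\Delta=u\chi$ by Lemma \ref{div}, with $\db u\in\chi\cF$. The entries of $\db(u^{-1}\h)$ then lie in $\cF$, so the following residues are defined.

\begin{Theorem}\label{t1}
For any core, any tower and either sign, the formulas
\begin{equation}\label{nf}
g=\pm\Res\frac{Y^*\h}{u},\qquad gL=\pm\Res\frac{t\,Y^*\h}{u},
\end{equation}
with $Y$ given by \eqref{Y}, define a smooth compatible pair near $0\in\R^n$. The characteristic polynomial of $L$ is $\chi$.
\end{Theorem}

We call this pair a \emph{model}. A \emph{holomorphic model} is defined in the same way on $\C^n$, with holomorphic $h_j$, $\phi(t,y)$ and $f=f(t)$, and with complex $c$.

The proof rests on a form of \eqref{comp} that sees only poles. For a symmetric tensor $h$ and a function $\Delta$, set
$$\nu=\tfrac12\dd\log\Delta,\qquad A_{ab}=\tfrac12(\partial_ah_{bc}+\partial_bh_{ac}-\partial_ch_{ab})\dd x^c+h_{ab}\nu .$$
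Call $(h,\Delta)$ \emph{admissible} for a $\cC$-module $\cE$ of singular $1$-forms if $\cE$ contains all regular forms, all $h(\partial_a,\cdot)$, $\nu$ and all $A_{ab}$. This property is independent of coordinates. It survives adding a regular tensor to $h$, multiplying $h$ and $\Delta$ by the same unit, and pulling back (with the regular forms added to $\cE$).

A regular vector field $X$ is \emph{leafwise} if $\cE(X)\subset\cC$. For such $X$, the function $X\Delta/\Delta$ is regular, and so is
\begin{equation}\label{lie}
\Delta\,\cL_X(h/\Delta)_{ab}=\partial_a(h_{bc}X^c)+\partial_b(h_{ac}X^c)-2A_{ab}(X).
\end{equation}

For a metric $g$ and a self-adjoint $L$ we always write
$$\sigma=t-L,\qquad\chi=\det\sigma,\qquad h=g\sigma^{-1}.$$

\begin{Lemma}\label{crit}
The pair $(g,L)$ is compatible if and only if the vector fields $h^{-1}\nu$ and $h^{-1}A_{ab}$, formed from $(h,\chi)$, have no poles in $t$. For nilpotent $L(\p)$, this says that $(h,\chi)$ is admissible for $\cE_L=\langle h(\partial_a,\cdot)\rangle$.
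\end{Lemma}

\begin{proof}
These fields are rational in $t$, and tend to $-\Lambda$ and $\nabla_a\partial_b$ as $t\to\infty$. So they have no poles exactly when
\begin{equation}\label{nuA}
\nu=-h(\Lambda,\cdot),\qquad A_{ab}=h(\nabla_a\partial_b,\cdot).
\end{equation}
The second equation is equivalent to $\nabla_ah_{bc}=-h_{ab}\nu_c-h_{ac}\nu_b$. Given the first, this is \eqref{comp} multiplied by $\sigma^{-1}$ on both sides. Finally, \eqref{comp} implies the first equation, since $\dd\log\chi=-\tr(\sigma^{-1}\nabla L)$.
\end{proof}

For a compatible pair the leafwise fields are the fields $\sigma\zeta$ with $\zeta$ regular. By \eqref{lie} and \eqref{nuA},
\begin{equation}\label{lie2}
(\sigma\zeta)\chi=-2g(\Lambda,\zeta)\chi,\qquad \chi\,\cL_{\sigma\zeta}(h/\chi)=\cL_\zeta g.
\end{equation}

In the next three lemmas $M$ is any manifold, $Y\in\cC^d$ satisfies $Y(t,\p)=0$, and in type (II) $f$ is a function on $\C\times M$ satisfying \eqref{f}. Condition \eqref{nd} is not assumed.

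\begin{Lemma}\label{adm}
The pair $(Y^*\h,\Delta)$ is admissible for $\cE_Y=\langle\Psi^{-1}\dd Y,\dd x\rangle$.
\end{Lemma}

\begin{proof}
Let $\cE_0$ be spanned by $\Phi^{-1}\dd Y$ and the flat forms. We first check that $\nu$ and the forms $A_{ab}$ of $h=Y^*\Phi^{-1}$ lie in $\cE_0$.

Compute in the variables $y$, treating $\phi$ as holomorphic and $f$ as constant. In type (I), $\nu=\phi_y\dd y/2\phi$ and $A=0$. In type (II), $\partial_a\Phi=\epsilon\,e_a\odot z$ gives $\nu=\epsilon z^\top\Phi^{-1}\dd y$ and $\partial_ah_{bc}=-h_{ab}\nu_c-h_{ac}\nu_b$, so again $A=0$. Substituting $Y$ adds $\Phi^{-1}(\partial_a\partial_bY,\dd Y)\in\cE_0$.

In type (I), the terms containing $\partial_{\bar y}\phi$ are flat by \eqref{CR}. In type (II), let $\psi$ be the last component of $\Phi^{-1}\dd Y$. The terms containing $\dd f$ are $\frac12(\Phi^{-1})_{rr}\dd f$ in $\nu$, and
$$-\tfrac12(\psi_b\,\partial_af+\psi_a\,\partial_bf)\psi+\tfrac12\bigl(\psi_a\psi_b+h_{ab}(\Phi^{-1})_{rr}\bigr)\dd f$$
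in $A_{ab}$. They lie in $\cE_0$, because \eqref{f} gives both $\dd f\in D^2\cE_0$ and $\partial_af\in D\cF$.

Now $A$ is linear in $h$, the module $t^{-k}\cE_0$ lies in $\cE_Y$, and $t^{-j}\dd Y_i\in\cE_Y$ for $i\le d_j$. Hence every summand of $\h$ contributes forms in $\cE_Y$.
\end{proof}

Let $L(\p)$ be nilpotent. We say that $Y$ is a \emph{pre-normal form} of $(g,L)$ if
\begin{equation}\label{pre}
Y\in\cO^d,\qquad\Delta=u\det(t-L)\ \text{ for a unit }u,\qquad uh\equiv\pm Y^*\h .
\end{equation}

\begin{Lemma}\label{cok}
Let $Y\in\cO^d$ and $\Delta=u\chi$. Then $\Psi\cC^d=\Psi'\cC^d$ for a matrix $\Psi'$ over $\cO$. The cokernels $\mathsf T_x$ of $\Psi'(\cdot,x)$, over real holomorphic functions on a small disc, form a vector bundle of rank $\deg\chi$. Multiplication by $t$ on $\mathsf T$ has characteristic polynomial $\chi$ and is self-adjoint for $\pm\Res u^{-1}\h(\cdot,\cdot)$. This form is non-degenerate if and only if \eqref{nd} holds.

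If $Y$ is a pre-normal form, then $\dd Y:TM\to\mathsf T$ is an isometry taking $L$ to $t$. In particular, \eqref{nd} holds and $\Psi^{-1}\dd Y\circ\sigma$ is regular.
\end{Lemma}

\begin{proof}
Write $\Psi=\Psi'+\chi^2Q$ by Lemma \ref{div}. Then $\Psi^{-1}\Psi'$ is regular and equals $\Id$ at $(0,\p)$, so $\det\Psi'$ is a unit times $\chi$. By the Smith normal form, $\mathsf T_x$ has the stated dimension and characteristic polynomial. Being a quotient of $(\R[t]/\chi)^d$ of constant rank, $\mathsf T$ is a smooth bundle.

The matrix $\h\Psi$ is regular. At $(0,\p)$ it is block triangular, and its diagonal blocks are $\Id_r$ and those in \eqref{nd}. Hence the principal part of $u^{-1}\h$ is $U\Psi'^{-1}$ with $U$ holomorphic, and $U=u^{-1}\h\Psi$ at $(0,\p)$, where $\Psi$ vanishes. The pairing $\Res a^\top\Psi'^{-1}b$ between the cokernels of $\Psi'^\top$ and $\Psi'$ is perfect, again by the Smith form. So our form is non-degenerate at $\p$ exactly when $U^\top$ maps onto the cokernel of $\Psi'^\top$. By Nakayama's lemma, this means that $U(0,\p)$ is invertible.

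If \eqref{pre} holds, then $g$ and $gL$ are the pull-backs by $\dd Y$ of the form and of its composition with $t$. Since $g$ is non-degenerate, $\dd Y$ is injective, and hence bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By the choice of the $n_i$, the map $\dd Y:TM\to\mathsf T$ is an isomorphism. Lemma \ref{cok} shows that \eqref{nf} defines a metric and a self-adjoint operator, and that $h$ is the principal part of $\pm u^{-1}Y^*\h$. Thus $\cE_L\subset\cE_Y$. The opposite inclusion holds because $\Psi^{-1}\dd Y\circ\sigma$ is regular. Lemmas \ref{adm} and \ref{crit} finish the proof.
\end{proof}

The next lemma lets us deform a pre-normal form.

\begin{Lemma}\label{hom}
Let $Y_\theta\in\cC^d$, $0\le\theta\le1$, be a smooth family with $Y_0=Y$ and $Y_\theta(t,\p)=0$. Suppose that either $\partial_\theta Y_\theta=\Psi(t,Y_\theta)\xi_\theta$, or $Y_\theta=Y_0+\theta\Delta_0^2\xi$, with $\xi$ regular. Then \eqref{f} holds for $Y_1$, the ratio $\Delta_1/\Delta_0$ is a unit, and $Y_1^*\h\equiv(\Delta_1/\Delta_0)Y_0^*\h$.
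\end{Lemma}

\begin{proof}
Consider the first case. In type (II), write the core part of the equation as $\partial_\theta Y=\Phi\xi$. Then $\partial_\theta D=2\epsilon(z\cdot\xi)D$, so $\partial_af\in D\cF$ for all $\theta$. It follows that
$$\partial_\theta(\Phi^{-1}\dd Y)\equiv\epsilon\bigl(z\cdot\xi-\xi z^\top\bigr)\Phi^{-1}\dd Y .$$
Hence the module in \eqref{f} does not depend on $\theta$. In all types we may now apply Lemma \ref{adm} on $M\times[0,1]$. There $\partial_\theta$ is leafwise, and we integrate \eqref{lie}.

In the second case $\partial_\theta\Delta=a\Delta_0^2+b\Delta^2$ with $a,b$ regular, the last term coming from \eqref{CR}. So $\psi=\Delta/\Delta_0$ solves $\partial_\theta\psi=\Delta_0(a+b\psi^2)$ and is a unit. We are therefore in the first case.
\end{proof}

\section{Pre-normal form at a $\gl$-regular point}\label{s3}

\begin{Proposition}\label{p1}
If $(g,L)$ is compatible and $L(\p)$ is a nilpotent Jordan block, then $(g,L)$ has a pre-normal form with $k=0$ and a core of type {\rm(I)}.
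\end{Proposition}

\begin{proof}
If $n=1$, then $g=\pm\dd x^2$ and $L=\lambda(x)$, and we take $Y=x$, $\phi=t-\lambda(y)$; see Remark \ref{r1}. Let $n\ge2$.

\medskip
\emph{Step 1: a closed form.} The $2\times2$ minors of $\chi h$ are divisible by $\chi$, and $\chi h(e,e)$ is a unit for some vector field $e$. Divide $\chi h(e,\cdot)$ by $\sqrt{\pm\chi h(e,e)}$ and reduce modulo $\chi$. We obtain a $1$-form $\alpha$, polynomial in $t$ of degree less than $n$, with $h\equiv\pm\alpha^2/\chi$ and with $\alpha(e)$ a unit. Put $\omega=\alpha/\chi$.

For leafwise $X$, the function $\omega(X)$ is regular. By \eqref{lie2}, so is $\chi\cL_X(\omega^2)=2\alpha\,\cL_X\omega$. Hence $\cL_X\omega$ and $i_X\dd\omega$ are regular. The leafwise fields and $e$ span $TM$, so $\dd\omega$ is regular. It is also rational in $t$ and vanishes at infinity. Therefore
$$\dd\omega=0,\qquad \chi\,\dd\alpha=\dd\chi\wedge\alpha,\qquad\alpha\wedge\dd\alpha=0 .$$
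In particular, flows tangent to $\ker\alpha$ multiply $\chi$ by non-vanishing smooth factors. Since $g=\pm\Res\alpha^2/\chi$ is non-degenerate, there are coordinates $x_0,\dots,x_{n-1}$ centred at $\p$ with $\alpha(\p)=\sum t^j\dd x_j$. Let $\Pi$ be the $(x_0,x_1)$-plane.

We look for
\begin{equation}\label{goal}
Y\in\cO\quad\text{with}\quad \dd Y\wedge\alpha\ \text{ divisible by }\chi,\qquad \dd Y(0,\p)\ne0 .
\end{equation}
If $\dd\chi(0,\p)\neq0$, take $Y=\chi$. In Steps 2 and 3 we assume $\dd\chi(0,\p)=0$.

\medskip
\emph{Step 2: first integrals over the two half-discs.} On $\Pi$, the kernel of $\alpha$ is spanned by $\partial_1-a(t,x)\partial_0$, where $a(t,0)=t$. Rescale $x$ by a small $\delta$ and cut off:
$$V=\partial_1-\bigl(t+\varrho(x)(a(t,\delta x)-t)\bigr)\partial_0 .$$
Here $\varrho=1$ on $[-2,2]^2$ and $\varrho$ is supported in $(-3,3)^2$. We construct a solution $Z^+$ of $VZ^+=0$ on $\R^2$ with the following properties. It is smooth in $(t,x,\delta)$ for $\im t\ge0$, and equals $x_0+tx_1$ for $\delta=0$. For $\im t>0$ it is holomorphic in $t$, and is an orientation-preserving diffeomorphism $\R^2\to\C$.

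For real $t$, let $y$ be the solution of $Vy=0$ equal to $x_0+tx_1$ for $x_1\le-3$. For $x_1\ge3$ it equals $s(t,x_0+tx_1)$, where $s(t,w)-w$ has compact support in $w$. Extend $s-w$ almost analytically in $(t,w)$, with compact support in $w$. Extend $y-x_0-tx_1$ almost analytically in $t$, without enlarging its support in $x$. Patch the two extensions over $3\le x_1\le4$, so that $y=s(t,x_0+tx_1)$ for $x_1\ge4$. Both differences are $\delta$ times smooth functions, and we keep this property.

On the strip $|x_1|\le5$ we have
$$(\operatorname{Re}y,\ \im y/\im t)=(x_0+x_1\operatorname{Re}t,\ x_1)+O(\delta),$$
together with derivatives. So for $\im t>0$ the map $y:\R^2\to\C$ is a proper local diffeomorphism, and hence a diffeomorphism. A function $G(y)$ is annihilated by $V$ exactly when
$$G_{\bar y}=\mu G_y,\qquad\mu=-Vy/V\bar y .$$
We examine $\mu$ as a function of $(t,y)$.
\begin{itemize}
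\item For $x_1\le-3$ it is zero.
\item On the strip, $Vy$ is flat on $\im t=0$ and $V\bar y=-2\mathrm i\,\im t\,(1+O(\delta))$. The derivatives of the inverse of $y$ grow at most like powers of $1/\im t$. So all derivatives of $\mu$ are $O((\im t)^\infty)$.
\item For $x_1\ge4$ it is the Beltrami coefficient of $s(t,\cdot)^{-1}$, which is smooth, and flat on $\im t=\im y=0$.
\end{itemize}
Thus $\mu$ is smooth up to $\im t=0$, is $O(\delta)$, and is supported in a fixed compact set. For such a family, the solution $G=y+O(1/y)$ of the Beltrami equation is a diffeomorphism of $\C$, jointly smooth in $y$ and the parameters \cite{AhB,ES}. Put $Z^+=G(y)$. The function $\db Z^+$ is annihilated by $V$, so it is an entire function of $Z^+$. It tends to zero at infinity, and so it vanishes. Finally set $Z^-(t,x)=\overline{Z^+(\bar t,x)}$ for $\im t\le0$.

\medskip
\emph{Step 3: matching modulo $\chi$.} Write $z^\pm(s)=Z^\pm(t,s,-1)$. For $m(t,s)=\sum_{i<n}m_i(s)t^i$ with complex-valued $m_i\in C_c^\infty(-1,1)$, and for $x$ near $0$, put
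$$Y^\pm(t,x)=Z^\pm(t,x)-\frac1{2\pi\mathrm i}\int\frac{m(t,s')\,\dd z^\pm(s')}{z^\pm(s')-Z^\pm(t,x)} .$$
The point $Z^+(t,x)$ stays on the upper side of the arc $z^+$, and $Z^-(t,x)$ on the lower side of $z^-$. A Cauchy integral with smooth density is smooth up to the arc from either side, also with respect to parameters. So $Y^\pm$ are first integrals of $V$, holomorphic for $\pm\im t>0$ and smooth up to the real axis.

For real $t$, let $(s,-1)$ lie on the trajectory of $V$ through $x$. The Plemelj formulas give
$$Y^+-Y^-=z^+(s)-z^-(s)-m(t,s)-\int K(t,s,s')\,m(t,s')\,\dd s',$$
where
$$K=\frac1{2\pi\mathrm i}\,\partial_{s'}\log\frac{z^+(s')-z^+(s)}{z^-(s')-z^-(s)} .$$
The functions $z^+-z^-$ and $t^iK$ are $\delta$ times smooth functions. By the Malgrange division theorem \cite{Mal}, modulo $\chi(t,\delta s,-\delta)$ they equal polynomials $\sum_{l<n}j_l(s)t^l$ and $\sum_{l<n}K_{li}(s,s')t^l$, whose coefficients are $O(\delta)$ in every $C^N$ norm. Choose $\varrho_1\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. The system
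$$m_l=\varrho_1\Bigl(j_l-\sum_i\int K_{li}\,m_i\,\dd s'\Bigr)$$
is a contraction in $C^0$. Its solution is smooth and is $O(\delta)$ in every $C^N$ norm. Fix a small $\delta$. Then $\partial_0Y^\pm(0,0)$ is close to $1$, and for real $t$ the jump $Y^+-Y^-$ is a smooth multiple of $\chi$ near $x=0$. Now undo the rescaling.

To extend $Y^\pm$ from $\Pi$ to $M$, reduce the polynomial $\alpha(\tau)$ modulo $(\tau-t)(\tau-\bar t)$ and take the kernel of the remainder. This is a real distribution of codimension two, smooth in $t\in\C$, contained in $\ker\alpha(t)$ and transversal to $\Pi$. For non-real $t$ it is $\ker\alpha\cap\ker\bar\alpha$, so it is integrable; for real $t$ this follows by continuity. Flows tangent to it preserve the span of $\alpha$ and the differential of $t$ on $\C\times M$. Extend $Y^\pm$ as constants along its leaves. They remain holomorphic in $t$, satisfy $\dd Y^\pm\wedge\alpha=0$, and have a jump $\chi b$ with $b$ smooth.

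A Cauchy integral in $t$ gives $b=b^+-b^-$, with $b^\pm$ holomorphic on the half-discs and smooth up to the real axis. The functions $Y^\pm-\chi b^\pm$ glue to a function $Y$ holomorphic in $t$. The quotient $\dd Y\wedge\alpha/\chi$ is bounded, hence holomorphic. So $Y(t,x)+\overline{Y(\bar t,x)}$ satisfies \eqref{goal}.

\medskip
\emph{Step 4: the function $\phi$.} Subtract $Y(t,\p)$ from $Y$ and reduce modulo $\chi$. This preserves \eqref{goal}. Modulo $\chi$, the form $\dd Y$ is a unit times $\alpha$. So the coefficients of $Y=\sum_{j<n}x_jt^j$ are new coordinates, and we now use them to define $\Pi$. We have $\omega\equiv\psi\,\dd Y$, where $\psi=\omega(\partial_0)$ and $\chi\psi$ is a unit. Since $\dd\omega=0$, the functions $V_j\psi$ lie in $\cO$, where $V_j=\partial_j-t^j\partial_0$.

On $\Pi$, solve $V_1\kappa=V_1\psi$ for real $t$ and extend $\kappa$ almost analytically. The function $\varphi=1/(\psi-\kappa)$ is regular, and $V_1(1/\varphi)$ and $\db(1/\varphi)$ are smooth and flat on $\im t=0$. Let $\tilde\phi(t,y)$ be an almost analytic extension of the function $\varphi(t,y,0)$ of two real variables. Then $\varphi-\tilde\phi(t,x_0+tx_1)$ is almost analytic in $t$ and zero for real $t$, so it is flat on $\im t=0$.

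For non-real $t$, the map $(t,x_0,x_1)\mapsto(t,x_0+tx_1)$ is a diffeomorphism onto a wedge, and the derivatives of its inverse grow at most like powers of $1/\im t$. Functions flat on $\im t=0$ therefore become functions flat on $\R^2$. Multiplying by a cut-off in $\im y/\im t$ extends them from a smaller wedge to $\C^2$. Hence $\varphi=\phi(t,x_0+tx_1)$ with $\phi$ smooth. The fields $V_1$ and $\db$ become $(\bar t-t)\partial_{\bar y}$ and $\db+x_1\partial_{\bar y}$, which proves \eqref{CR}.

Finally, join $x\in M$ by a segment to the point of $\Pi$ given by the remainder of $Y(\tau,x)$ modulo $(\tau-t)(\tau-\bar t)$. The value $Y(t,\cdot)$ is constant on this segment, so its direction is a combination of the $V_j$. Thus $\psi$ changes along it by a smooth function of $(t,x)$. It follows that $\psi-1/\phi(t,Y)$ is smooth, and it is regular by \eqref{CR}. So $\phi(t,Y)=u\chi$ for a unit $u$, and $\omega\equiv\dd Y/\phi$. This gives $uh\equiv\pm\dd Y^2/\phi$.
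\end{proof}

\section{Pre-normal form at a point where the rank drops}\label{s4}

\begin{Proposition}\label{p2}
Let $(g,L)$ be compatible, with $L(\p)$ nilpotent and $d=\dim\ker L(\p)\ge2$. If the rank of $L$ is not constant near $\p$, then $(g,L)$ has a pre-normal form with $k=0$ and a core of type {\rm(II)} with $r=d$.
\end{Proposition}

We keep these hypotheses throughout the section. Put $B=\nabla\Lambda$. Differentiating \eqref{comp} gives
\begin{equation}\label{ric}
[R(\xi,\eta),L]=B\xi\odot\eta-B\eta\odot\xi .
\end{equation}
Multiplying by $L$ and taking the trace shows that $BL=LB$.

Write $\chi=t^m\chi_0$, where the germ $q=\chi_0|_{t=0}$ is not zero. By \eqref{lie2},
\begin{equation}\label{q}
(L\zeta)q=2g(\Lambda,\zeta)q .
\end{equation}

\begin{Lemma}\label{euler}
There is a vector field $E$ vanishing at $\p$ with the following properties.
\begin{itemize}
\item[\rm(i)] Its linear part is diagonalisable, with eigenvalues in $\{1,2\}$.
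\item[\rm(ii)] $Eq=cq$ for a smooth function $c$ with $c(\p)=2$.
\item[\rm(iii)] Either $E$ has the form $L\zeta$, or both $y_1E$ and $y_2E$ do, for some functions with $\dd y_1\wedge\dd y_2\ne0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $K=\ker L(\p)$. Suppose first that $g(\Lambda,\zeta)=1$ for some $\zeta\in K$. Extend $\zeta$ so that $\nabla\zeta(\p)=0$, and put $E=L\zeta$. Then $\nabla_\xi E=\xi+g(\xi,\zeta)\Lambda$ at $\p$, which gives (i), and \eqref{q} gives (ii).

Now suppose $\Lambda(\p)\perp K$. Transport a vector $z\in K$ parallel along a geodesic from $\p$ orthogonal to it. Then
$$\nabla_{\dot x}(Lz)=g(\Lambda,z)\dot x,\qquad \nabla_{\dot x}\,g(\Lambda,z)=g(B\dot x,z).$$
Evaluating \eqref{ric} on $(z,z)$, with $\xi=\dot x$ and $g(\eta,z)=1$, shows that $g(B\dot x,z)=O(|Lz|)$. By Gronwall's inequality, $Lz=0$ along the geodesic.

Use normal coordinates $x$ and the radially parallel frame. Let $E$ be the radial field, whose components are $x$. Integrating \eqref{comp} gives $L=L_0+x\odot w$, with $L_0=L(\p)$ and $w$ smooth. We have shown that $g(w,z)=0$ whenever $z\in K$ and $g(x,z)=0$. For a basis $z_i$ of $K$ this means $g(x,z_i)g(w,z_j)=g(x,z_j)g(w,z_i)$. Since $d\ge2$, it follows that $w=\kappa_0x+L_0w'$ with smooth $\kappa_0$ and $w'$. Hence
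$$L=TL_0T^*+\kappa\,x\otimes x,\qquad T=\Id+x\otimes w',$$
with $\kappa$ smooth. For $\zeta_i=(T^*)^{-1}z_i$ and $y_i=g(E,\zeta_i)$ we get $L\zeta_i=\kappa y_iE$. Here $y_i$ is a unit times $g(x,z_i)$. Differentiating $g(L\zeta_i,\zeta_i)=\kappa y_i^2$ gives
\begin{equation}\label{kap}
2g(\Lambda,\zeta_i)\,\zeta_i=y_i^2\,\dd\kappa+2\kappa y_i\,g(\nabla E,\zeta_i).
\end{equation}
Take the exterior product with $\zeta_i$ and use $\nabla E=\Id+O(|x|)$. We obtain $y_i\,\dd\kappa\wedge\zeta_i=O(|x||\kappa|)$. So $\dd\kappa=O(|\kappa|)$ along every ray on which $y_1y_2\ne0$. If $\kappa(\p)=0$, then $\kappa$ vanishes identically and $L$ has constant rank, contrary to the hypothesis. Thus $\kappa(\p)\neq0$, which proves (iii).

Evaluating \eqref{kap} on $E$ gives $2g(\Lambda,\zeta_i)=y_i(2\kappa+E\kappa)$. By \eqref{q}, (ii) holds with $c=2+E\kappa/\kappa$.
\end{proof}

\begin{Lemma}\label{poin}
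We have $q(\p)=0$, and $q$ is not a zero divisor. Moreover:

{\rm(a)} If $a\ge1$, $G\in\fC$ and $XG\in\chi_0^a\fC$ for all leafwise $X$, then $G\in\R[[t]]+\chi_0^a\fC$.

{\rm(b)} Let $T$ be a symmetric $2$-tensor such that $\chi T$, $i_XT$ and $\cL_XT$ have coefficients in $\fC$ for all leafwise $X$. Then $T$ has coefficients in $\fC$.
\end{Lemma}

\begin{proof}
By Sternberg's theorem \cite{St}, a smooth source is smoothly conjugate to its resonant polynomial normal form. So in suitable coordinates $(x',x'')$, of weights $1$ and $2$, the backward flow of $E$ is
$$\varphi_\tau(x',x'')=\bigl(e^{-\tau}x',\ e^{-2\tau}(x''-\tau R(x'))\bigr),\qquad R\text{ quadratic}.$$
Divide $\chi_0$ by the unit $\exp\int_0^\infty(c-2)\circ\varphi_\tau\,\dd\tau$. Then $q\circ\varphi_\tau=e^{-2\tau}q$. By Taylor's formula, $q$ is a non-zero polynomial of weight $2$, which proves the first claim. Consequently, a fraction lying in both $t^{-1}\fC$ and $\chi_0^{-a}\fC$ lies in $\fC$.

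Note also that if $y_1\psi$ and $y_2\psi$ are smooth, then so is $\psi$. By (iii) and the formula $\cL_{yE}T=y\cL_ET+\dd y\odot i_ET$, the hypotheses therefore hold at $t=0$ with $E$ in place of $X$. We work on one neighbourhood that $\varphi_\tau$, $\tau\ge0$, maps into itself.

(a) For $G_0=G|_{t=0}$ we have $EG_0=q^ab$ with $b$ smooth. Hence
$$G_0=G_0(\p)+q^ab_0,\qquad b_0=\int_0^\infty e^{-2a\tau}b\circ\varphi_\tau\,\dd\tau .$$
The series $(G-G_0(\p)-\chi_0^ab_0)/t$ satisfies the same hypothesis, and we iterate.

(b) Write $T=t^{-j}(T_0+tT_1+\dots)$, where $j\ge0$ and $t^j\chi_0T$ has coefficients in $\fC$. The tensors $Q=qT_0$, $i_ET_0$ and $\cL_ET_0$ are smooth, and the last two vanish if $j>0$. The function $Q(E,E)=q\,T_0(E,E)$ has weight at least $3$. So $Q(\p)$ vanishes on the $x'$-directions, and $\varphi_\tau^*T_0=e^{2\tau}\varphi_\tau^*Q/q\to0$. Therefore
$$T_0=\int_0^\infty\varphi_\tau^*\cL_ET_0\,\dd\tau .$$
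If $j>0$, this is zero and we may lower $j$. If $j=0$, it is smooth, and we iterate with $(T-T_0)/t$.
\end{proof}

For a function $\rho(t,x)$, define a symmetric tensor, a $1$-form and a function by
$$P=h(B+\rho),\qquad\gamma=\dd\rho-2P(\Lambda,\cdot),\qquad J=\chi\bigl(\rho-h(\Lambda,\Lambda)\bigr)=\rho\chi+\tfrac12\Lambda\chi .$$
On $\widehat T=TM\oplus\R v$ consider the connection and the bivector
$$\widehat\nabla_\xi\eta=\nabla_\xi\eta-P(\xi,\eta)v,\qquad\widehat\nabla_\xi v=\xi,\qquad \cH=\sigma+\Lambda\odot v+\rho\,v\otimes v .$$
The connection preserves the volume form given by $g$ and $v$, and $\det\cH=\pm J$. Direct differentiation using \eqref{comp} gives
\begin{equation}\label{H}
\widehat\nabla\cH=\gamma\otimes v\otimes v,\qquad \dd J=\chi\gamma .
\end{equation}
The curvature satisfies $\widehat Rv=0$ and $\widehat R(\xi,\eta)\zeta=R'(\xi,\eta)\zeta-C(\xi,\eta,\zeta)v$, where
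\begin{align*}
R'(\xi,\eta)\zeta&=R(\xi,\eta)\zeta-P(\eta,\zeta)\xi+P(\xi,\zeta)\eta,\\
C(\xi,\eta,\zeta)&=(\nabla_\xi P)(\eta,\zeta)-(\nabla_\eta P)(\xi,\zeta).
\end{align*}
Differentiate \eqref{H} and alternate. The $S^2TM$ component says that $W=h(R'(\cdot,\cdot)\cdot,\cdot)$ is skew in its last two arguments. Since $W$ satisfies the first Bianchi identity, it has all the symmetries of a curvature tensor. The $TM\odot v$ component is
\begin{equation}\label{cot}
R'(\xi,\eta)\Lambda-\sigma\,C(\xi,\eta,\cdot)=\gamma(\eta)\xi-\gamma(\xi)\eta .
\end{equation}

\begin{Lemma}\label{LP}
Let $\mathcal A$ be $\fC$ or $\cO[t^{-1}]$. If $\rho$ and $\gamma$ have coefficients in $\mathcal A$, then so does $\cL_XP-\gamma(X)h$ for every leafwise $X=\sigma\zeta$ with $\zeta$ over $\mathcal A$.
\end{Lemma}

\begin{proof}
We compute modulo $\mathcal A$, using that $i_XP$ and $i_\Lambda P$ have coefficients in $\mathcal A$. Since $\nabla_\eta X=\sigma\nabla_\eta\zeta-(\Lambda\odot\eta)\zeta$,
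\begin{align*}
(\cL_XP)(\eta,\eta)&=C(X,\eta,\eta)+(\nabla_\eta i_XP)(\eta)+P(\nabla_\eta X,\eta)\\
&\equiv C(X,\eta,\eta)-g(\Lambda,\zeta)P(\eta,\eta).
\end{align*}
By \eqref{cot}, $C(X,\eta,\eta)\equiv W(X,\eta,\Lambda,\eta)+\gamma(X)h(\eta,\eta)$. By the symmetries of $W$,
$$W(X,\eta,\Lambda,\eta)=-g(R'(\Lambda,\eta)\eta,\zeta)\equiv g(\Lambda,\zeta)P(\eta,\eta).$$
Adding up gives the claim.
\end{proof}

We need one algebraic observation. Let $\cH=\diag(\lambda_0,\dots,\lambda_n)$, with $\lambda_i=\pm t^{l_i}$ for $i<n$. Then
\begin{equation}\label{alg}
\tr\Theta=0,\ \ \Theta\cH\text{ skew}\quad\Longrightarrow\quad\Theta=\cH S,\ \ S\text{ skew},\ \ S_{ij}=\Theta_{ij}/\lambda_i\ \ (i<n).
\end{equation}
The trace condition is used only to get $\Theta_{nn}=0$.

\begin{Lemma}\label{formal}
There is $\rho=\rho_\infty\in\fC$ for which $\gamma=0$ and $P$ has coefficients in $\fC$. For this $\rho$, the bundle $\widehat T$ has a unimodular frame over $\fC$ with the following properties.
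\begin{itemize}
\item[\rm(i)] $\cH=\diag(\lambda_0,\dots,\lambda_n)$, where $\lambda_i=\pm t^{l_i}$ for $i<n$ and $\lambda_n=f_\infty\in\R[[t]]$.
\item[\rm(ii)] $\lambda_0=\pm1$, and the component $v_0$ of $v$ is a unit. For a set $I\subset\{1,\dots,n-1\}$ of $n-d$ indices, $\lambda_i=\pm1$ and $v_i(t,\p)=0$.
\item[\rm(iii)] For $i<n$, the $i$-th row of the connection matrix is divisible by $\lambda_i$.
\end{itemize}
\end{Lemma}

\begin{proof}
For $\rho=0$ we have $J=t^mG$ with $G=\frac12\Lambda\chi_0$, and \eqref{H} gives $(\sigma\zeta)G=-2\chi_0\,g(B\Lambda,\zeta)$. By Lemma \ref{poin}(a), $G+\rho_\infty\chi_0\in\R[[t]]$ for some $\rho_\infty$. For this choice $\dd J=0$, so $\gamma=0$. Lemmas \ref{LP} and \ref{poin}(b) show that $P$ has coefficients in $\fC$.

Now $\cH$ is parallel. Let $\cH_0$ be its value at $t=0$, whose projection to $\widehat T/v$ is $-L$. If $v\notin\im\cH_0$ at $\p$, then $\operatorname{rank}L\le\operatorname{rank}\cH_0=\operatorname{rank}L(\p)$ everywhere, and the rank of $L$ is constant near $\p$. Hence $v\in\im\cH_0$ at $\p$.

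Regard $\cH(\p)$ as a bilinear form on $\widehat T_\p^*[[t]]$. The annihilator of $v$ contains an $(n-d)$-dimensional space on which $\cH_0$ is non-degenerate. Diagonalise over $\R[[t]]$ on this space, which gives the indices $I$, and on its orthogonal complement. At most one diagonal entry is zero, since $\cH(\p)$ has the minor $\pm t^n$. Since $v\in\im\cH_0$, some index outside $I$ can serve as the index $0$. Among the remaining indices, put one of highest order last. Normalise the other entries, and rescale the last vector to make the frame unimodular. Parallel transport along the geodesics from $\p$ gives a frame with (i) and (ii).

By \eqref{alg}, $\widehat R=\cH S$, where $S$ is a $2$-form with values in skew forms on $\widehat T$, with coefficients in $\fC[t^{-1}]$. The covector $Sv$ annihilates $v$ and is killed by $\cH$, hence by $\sigma$; so it is zero. Thus $S$ is the pull-back of $\pm W$ from $\widehat T/v$. The second Bianchi identity gives $\cH\,\dd^{\widehat\nabla}S=0$, and so $\dd^{\widehat\nabla}S=0$ by skewness.

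Suppose that $S$ has a pole at $t=0$, with leading coefficient $S_0$. Then $\cH_0S_0=0$. Along a geodesic from $\p$, the parallel transport of $v(\p)$ at $t=0$ has the form $a\dot x+bv$ with $\dot a=-b$, and it lies in $\im\cH_0$. Since $a\ne0$ away from $\p$, the values of $S_0$ annihilate the radial field $x\partial_x$. By the pair symmetry of $W$, also $i_{x\partial_x}S_0=0$. In our frame the connection matrix vanishes on $x\partial_x$. So $\dd^{\widehat\nabla}S_0=0$ gives $\cL_{x\partial_x}S_0=0$, entry by entry. A smooth $2$-form invariant under dilations is zero, which is a contradiction.

Hence $S$ has no pole. In the radial frame the connection matrix is $\int_0^1\tau\,\widehat R_{\tau x}(x,\cdot)\,\dd\tau$, and $\cH$ is constant. This proves (iii).
\end{proof}

So far we have seen only the Taylor series at $t=0$. The next lemma controls the non-zero eigenvalues, real or not.

\begin{Lemma}\label{true}
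For every $N$ there is $\rho\in\cO$ such that $\rho-\rho_\infty\in t^N\chi\fC$, the tensor $P$ has coefficients in $\cO$, and $(\sigma\partial_a)J\in\chi^2\cO[t^{-1}]$ for all $a$.
\end{Lemma}

\begin{proof}
Let $\mathcal A=\cO[t^{-1}]$, and let $\mathcal K$ be the cokernel of $\sigma$ over $\mathcal A$. We first show that $B$ acts on $\mathcal K$ as a scalar. Since $\mathcal K$ is finitely presented, this can be checked after localising at each prime of $\mathcal A$.

By Lemma \ref{formal}(i), the ideal of $n$-minors of $\cH$ in $\fC$ contains a power of $t$. So does the larger ideal of $(n-2)$-minors of $\sigma$. Truncating the coefficients of this relation, we see that the $(n-2)$-minors of $\sigma$ generate the unit ideal of $\mathcal A$. Hence each localisation of $\mathcal K$ is the cokernel of a $2\times2$ matrix $\sigma_2$, and $B$ is represented by a $2\times2$ matrix $B_2$. By \eqref{ric}, $B\xi\odot\eta=B\eta\odot\xi$ in $S^2\mathcal K$. With $\mathsf j=e_1\otimes e_2-e_2\otimes e_1$, this says that $B_2\mathsf j-\sigma_2Q$ has zero symmetric part for some $Q$. So it is a multiple of $\mathsf j$, and $B_2$ is scalar modulo the image of $\sigma_2$.

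Thus there is $\beta\in\mathcal A$ such that, for $\rho=\beta$, the tensor $P$ has coefficients in $\mathcal A$. By Lemma \ref{LP}, so does $\gamma(X)h$ for $X=\sigma\partial_a$.

We claim that for a dense set of points $x$, the tensor $\chi h$ does not vanish at any non-zero eigenvalue of $L(x)$. Otherwise it vanishes, on some open set, at a smooth eigenvalue $\lambda(x)\ne0$. By \eqref{nuA}, the polynomial $\chi h(\dot x,\dot x)$ is constant along geodesics; these are the integrals of \cite{MT}. Along a non-null geodesic it is a non-zero polynomial with root $\lambda$. So $\lambda$ is locally constant. Following geodesics back to $\p$, we find that $\chi h$ vanishes at $(\lambda,\p)$. This is impossible, since $\lambda-L(\p)$ is invertible.

At the points of this dense set, $\gamma(X)/\chi$ has no non-zero poles. By Weierstrass division and continuity, $\gamma(X)\in\chi\mathcal A$. Hence $XJ\in\chi^2\mathcal A$ by \eqref{H}. Lemma \ref{poin}(a), with $a=2$, now gives
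$$(\beta-\rho_\infty)\chi=J|_{\rho=\beta}-J|_{\rho=\rho_\infty}=c(t)+\chi^2\kappa,\qquad c\in\R((t)),\quad\kappa\in\fC[t^{-1}].$$
The series $c$ is divisible by $\chi$. Since $q(\p)=0$, comparing leading coefficients gives $c=0$. Let $\kappa'$ be a sufficiently long truncation of $\kappa$, and put $\rho=\beta-\chi\kappa'$. Then $\rho$ and $P$ have coefficients in $\mathcal A$, and their Laurent series have no poles. So they have coefficients in $\cO$. The condition on $J$ is preserved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Take $\rho$ from Lemma \ref{true} with $N$ large, and truncate the frame of Lemma \ref{formal} at a high order. In the truncated frame, $\cH$ has the form (i) modulo a high power of $t$. The Gram--Schmidt process and a rescaling then give a unimodular frame over $\cO$ in which
$$\cH=\diag(\lambda_0,\dots,\lambda_{n-1},\lambda_n),$$
with the same $\lambda_i$ for $i<n$, and with $\lambda_n=\pm J/(\lambda_0\cdots\lambda_{n-1})\in\cO$. This frame agrees with the formal one to high order, so (iii) still holds. Now apply a special pseudo-orthogonal transformation over $\cO$ in the indices $\{0\}\cup I$, to make $v_i=0$ identically for $i\in I$. It preserves $\cH$ and (iii).

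Let $\Omega$ be the connection matrix. Write $v=v'+v_ne_n$, and put $w=\sum_{i<n}(v_i/\lambda_i)e_i$ and $b=\sum_{i<n}v_i^2/\lambda_i$. Since $\chi=\pm\operatorname{adj}\cH(v,v)$, equations \eqref{H} read
$$\dd\cH+\Omega\cH+\cH\Omega^\top=\gamma\,vv^\top,\qquad\dd\lambda_n=(v_n^2+b\lambda_n)\gamma .$$
The matrix
$$\Omega_1=\gamma\bigl((\tfrac12v'+v_ne_n)w^\top-\tfrac12b\,e_ne_n^\top\bigr)$$
satisfies the same first equation. It has trace zero, and $\Omega_1v=\frac12b\gamma\,v$. Like $\gamma$, it is divisible by a high power of $t$. By \eqref{alg} and (iii), $\Omega=\Omega_1+\cH S$ with $S$ skew and regular. Therefore
\begin{equation}\label{sol}
\xi=\widehat\nabla_\xi v=\dd v(\xi)+\cH S(\xi)v\pmod v .
\end{equation}

Put $z_i=v_i/v_0$, and identify $TM=\widehat T/v$ with $\R^n$ by $a\mapsto(a_i-z_ia_0)_{i\ge1}$. Then $\sigma$ becomes $\Phi_n=\diag(\lambda_1,\dots,\lambda_n)+\lambda_0zz^\top$. The covector $Sv$ annihilates $v$, so the right side of \eqref{sol} becomes $v_0\,\dd z+\Phi_n\cdot(\text{regular})$. Hence
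$$h\equiv v_0^2\,\Phi_n^{-1}(\dd z,\dd z),\qquad\chi=\pm v_0^2\det\Phi_n .$$
Since $z_i=0$ for $i\in I$, the matrix $\Phi_n$ is the direct sum of $\diag(\lambda_i)_{i\in I}$ and a $d\times d$ matrix $\Phi$. Counting ranks shows that $\Phi(0,\p)=0$. Let $c$ be a long Taylor polynomial of the remaining components of $z(t,\p)$, and put $Y=z-z(t,\p)$ in these components. If $z(t,\p)\neq c$, first subtract from $z$ the vector $\chi^2\,(z(t,\p)-c)/t^{2n}\in\chi^2\cO^d$. A change of $z$ or of $\lambda_n$ by a regular multiple of $\chi^2$ alters $\Phi^{-1}(\dd z,\dd z)$ by a regular tensor, and $u$ by a multiple of $\chi$. So \eqref{pre} holds, with $\lambda_n$ in place of $f$.

By Lemma \ref{true} and Borel's lemma, there is $\kappa\in\cC$ such that $f=\lambda_n-\chi^2\kappa$ has Taylor series $f_\infty$. Replacing $\lambda_n$ by $f$ preserves \eqref{pre}, and $\db f\in\chi^2\cF$. The functions $(\sigma\partial_a)f/\chi^2$ lie in $\cC[t^{-1}]$ and have zero Laurent series, so they are flat. Thus $\dd f\in\chi^2\cF\cE_L$. Since $\cE_L\subset\langle\Phi^{-1}\dd Y,\dd x\rangle$ by \eqref{pre}, this is \eqref{f}.
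\end{proof}

\section{Normal forms}\label{s5}

It remains to treat points near which the rank of $L$ is constant. They produce the tower.

\begin{Proposition}\label{p3}
Let $(g,L)$ be compatible, with $L(\p)$ nilpotent and $d=\dim\ker L$ constant. Then $\ker L$ is integrable, and $(gL,L)$ descends to a compatible pair $(\check g,\check L)$ on the leaf space $\check M$. If $(\check g,\check L)$ has a pre-normal form, then so does $(g,L)$, with the same core and with $k$ increased by one.
\end{Proposition}

\begin{proof}
For a section $X$ of $\ker L$ we have $0=g((\nabla_\xi L)X,X)=2g(\Lambda,X)g(\xi,X)$. So $\Lambda=L\Lambda'$ with $\Lambda'$ smooth. Since $\sigma X=tX$, formulas \eqref{lie2} give $X\chi=0$ and $t\cL_Xh=\cL_Xg$. Thus $th-g=gL\sigma^{-1}$ is annihilated by $i_X$ and $\cL_X$. Expanding at $t=\infty$, we see that $\ker L=\ker gL$ is integrable, that $gL$ and $L$ descend, and that
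$$th=g+\check h,\qquad\chi=t^d\check\chi .$$
We omit the pull-back to $M$ from the notation. By \eqref{nuA}, $\nu=-\check h(\Lambda',\cdot)$, and the forms $A_{ab}$ of $\check h$ equal $\check h(\nabla_a\partial_b,\cdot)-g_{ab}\nu$. So the quotient pair is compatible by Lemma \ref{crit}.

Let $\check Y$ be its pre-normal form. Then $\pm\check u\,th=\check Y^*\check\h+s$ with $s$ regular. Take a $d$-dimensional submanifold $\mathsf S$ through $\p$, transversal to $\im L(\p)$. By Lemma \ref{cok}, $\dd\check Y(0,\p)$ is surjective and annihilates $\im L(\p)$. So for real $t$ we can complete $\check Y$ to coordinates $y=(\check Y,y')$ on $\mathsf S$, centred at $\p$. Let $h_1$ be $s|_{\mathsf S}$ at $t=0$, written in these coordinates, and put
$$\h=t^{-1}(h_1+\check\h),\qquad\text{so that}\quad\Delta=t^d\check\Delta .$$
On $\mathsf S$, the tensor $\check uh\mp y^*\h$ is smooth.

Choose fields $\zeta_1,\dots,\zeta_{n-d}$ whose images span $\im L(\p)$. For real $t$, every point near $\p$ is uniquely of the form $\exp(\sum a_i\sigma\zeta_i)\,\mathsf s$ with $\mathsf s\in\mathsf S$ and $a$ small. Replacing $a$ by $(1-\theta)a$ gives a homotopy $\varphi_\theta$ from the identity to a retraction onto $\mathsf S$. It fixes $\p$, and its velocity is $\sigma$ times a smooth vector. Apply \eqref{lie} to $\partial_\theta$ on $M\times[0,1]$. We find that $\varphi_1^*$ changes $\chi$ by a unit, and $h/\chi$ by a smooth tensor divided by $\chi$. So $y\circ\varphi_1$ satisfies the last two conditions of \eqref{pre} at the level of formal series in $t$.

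We now pass to complex $t$. By Lemma \ref{cok}, $Z_\theta=\check Y\circ\varphi_\theta$ satisfies an equation
$$\partial_\theta Z=\check\Psi(t,Z)\xi_\theta,\qquad\xi_\theta(t,\p)=0,$$
up to terms flat at $t=0$, which come from the dependence of $f$ on $x$. Replace $\xi_\theta$ by its Taylor polynomial in $t$ of a large degree $N$, and solve this equation for complex $t$ with $Z_0=\check Y$. The function $\db Z$ satisfies a linear equation with zero initial value and with forcing term in $\check\chi^2\cF$. So $\db Z_1\in\check\chi^2\cF$, and we may divide $Z_1$ by $t^N\check\chi^2$.

Let $Y$ consist of the remainder of this division and of the Taylor polynomial of $y'\circ\varphi_1$ of degree $N$. By the two cases of Lemma \ref{hom}, $\Delta=u\chi$ for a unit $u$, and $t(uh\mp Y^*\h)$ is regular. Moreover, $Y$ agrees with $y\circ\varphi_1$ modulo $t^N$, and $\Delta$ has order at most $n$ in $t$ at every point. So for large $N$ this regular tensor vanishes at $t=0$. This proves \eqref{pre}.
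\end{proof}

\begin{Theorem}\label{t2}
Let $(g,L)$ be a smooth compatible pair of any dimension and signature, and let $L(\p)$ be nilpotent. Then there are smooth coordinates near $\p$ in which $(g,L)$ is a model \eqref{nf}. Likewise, a holomorphic compatible pair with $L(\p)$ nilpotent is a holomorphic model.
\end{Theorem}

\begin{proof}
Propositions \ref{p1}, \ref{p2} and \ref{p3} cover all cases. By induction on $n$, starting with the empty core for $n=0$, they give a pre-normal form $Y$. It satisfies \eqref{nd} by Lemma \ref{cok}. We deform $Y$ into the space $\mathsf V\cong\R^n$ of polynomial vectors \eqref{Y}.

In type (II), replace $f$ for the moment by its remainder modulo $\chi^2$, so that $\Psi$ is holomorphic in $(t,y)$. Consider $(1-\theta)Y+w$ on $M\times[0,1]\times\mathsf V$. As in Lemma \ref{cok}, the cokernels of $\Psi$ form a bundle near $\{\p\}\times[0,1]\times\{0\}$, and $\mathsf V$ maps isomorphically onto its fibres. So the condition
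$$\partial_\theta w-Y\in\Psi\bigl(t,(1-\theta)Y+w\bigr)\cC^d,\qquad w|_{\theta=0}=0,$$
is a smooth ordinary differential equation for $w\in\mathsf V$, with parameter $x$. At $x=\p$ its solution is zero. Hence for $x$ near $\p$ the solution exists up to $\theta=1$.

The family $Y_\theta=(1-\theta)Y+w$ satisfies $\partial_\theta Y_\theta\in\Psi\cC^d$. In type (II), the formula for $\partial_\theta D$ in Lemma \ref{hom} shows that $\det\Psi$ remains a unit times $\chi$. So restoring $f$ does not change $\Psi\cC^d$. By Lemma \ref{hom}, $Y_1:M\to\mathsf V$ is a pre-normal form. By Lemma \ref{cok}, it is a local diffeomorphism. Taking residues in \eqref{pre} gives \eqref{nf}.

In the holomorphic case the proofs of Theorem \ref{t1} and of the above apply with $\cC=\cO$ the holomorphic germs, $\cF=0$, $\fC$ the formal series with holomorphic coefficients, and $t$ complex throughout. There are three changes.
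\begin{itemize}
\item Steps 2--4 of Proposition \ref{p1} reduce to the Frobenius theorem. It gives a first integral $Y$ of $\alpha$, and then $\omega=\dd Y/\phi(t,Y)$ since $\dd\omega=0$.
\item The Poincar\'e--Dulac theorem replaces Sternberg's.
\item At the end of Proposition \ref{p2}, Borel's lemma is replaced by Weierstrass division of $\lambda_n$ by $\chi_0^2$, with respect to a coordinate in which $q$ is regular. By uniqueness of formal division the remainder is $f_\infty$. So $f_\infty$ and $\kappa$ converge, and we take $f=f_\infty(t)$.\qedhere
\end{itemize}
\end{proof}

\begin{Theorem}\label{t3}
Near any point $\p$, a smooth compatible pair has the form
\begin{equation}\label{glue}
L=\bigoplus_\lambda L_\lambda,\qquad g=\sum_\lambda g_\lambda\prod_{\mu\ne\lambda}\chi_\mu(L_\lambda)\qquad\text{on }\ M=\prod_{\im\lambda\ge0}M_\lambda .
\end{equation}
Here $\lambda$ and $\mu$ run over the distinct eigenvalues of $L(\p)$, and $\chi_\mu$ is the characteristic polynomial of $L_\mu$. The pair $(g_\lambda,L_\lambda-\lambda)$ is a model on $M_\lambda$ if $\lambda$ is real, and a holomorphic model if $\im\lambda>0$. The pair belonging to $\bar\lambda$ is the complex conjugate of the pair belonging to $\lambda$. Conversely, every pair \eqref{glue} is compatible.
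\end{Theorem}

\begin{proof}
This is Theorems \ref{t1} and \ref{t2} combined with the splitting and gluing of \cite{BMs}. We include the argument in order to cover the complex factors.

By \cite[Section 3]{BKM1}, a Nijenhuis operator splits locally into a direct product, according to the real eigenvalues and the conjugate pairs of eigenvalues of $L(\p)$. A factor of the second kind is a complex manifold, on which the operator is holomorphic with eigenvalues in the upper half-plane. The generalised eigenspaces in the complexified tangent bundle are $g$-orthogonal. So \eqref{glue} defines forms $g_\lambda$ on them, which a priori depend on all the coordinates.

For $t$ near $\lambda$ we have $\chi=u\chi_\lambda$ and $h\equiv uh_\lambda$, where $u=\prod_{\mu\neq\lambda}\chi_\mu$ and $h_\lambda=g_\lambda(t-L_\lambda)^{-1}$. Let $X$ be a coordinate field of another factor, or an antiholomorphic coordinate field of $M_\lambda$. It is leafwise near $t=\lambda$, and $X\chi_\lambda=0$. By \eqref{lie2}, $\cL_Xh_\lambda$ has no poles, so it is zero. Thus $g_\lambda$ is a metric on $M_\lambda$, holomorphic if $\lambda$ is not real.

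Once this is known, $(h,\chi)$ is admissible near $t=\lambda$ exactly when $(h_\lambda,\chi_\lambda)$ is. By Lemma \ref{crit}, the pair \eqref{glue} is compatible if and only if all its factors are.
\end{proof}

\section{Examples}\label{s6}

\begin{itemize}
\item Core (I) with $k=0$ and $\phi=t-\lambda(y)$ gives $g=\pm\dd x^2$, $L=\lambda(x)$. Gluing such factors by \eqref{glue} gives the formulas of Dini and Levi-Civita for simple spectrum.

\item Core (0) gives $u=1$ and $\nabla L=0$. These are the metrics described by Boubel \cite{Bou}.

\item Take core (I) with $k=0$ and $\phi=t^2-c(y)$, where $c\ge0$ is any smooth function with $c(0)=0$. Remark \ref{r1} applies. The eigenvalues are the two roots of $t^2=c(x_0+tx_1)$. They collide exactly where $c(x_0)=0$, and the zero set of $c$ may be any closed set containing $0$.

\item Take core (I) with $\phi=t-y_1$, $k=1$ and any $d$. With $Y_1=x_0+tx_1$ we have $u=1-x_1$, and
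$$g=\frac{h_1(x_0,y_2,\dots,y_d)}{1-x_1}+\frac{2\,\dd x_0\,\dd x_1+\lambda\,\dd x_1^2}{(1-x_1)^2},\qquad\lambda=\frac{x_0}{1-x_1}.$$
The eigenvalue $\lambda$ passes through the constant eigenvalue $0$, which has multiplicity $d$.

\item Take core (II) with $k=0$, $\Phi=\diag(-1,0)+zz^\top$ and $z=(1+y_1,\,t+y_2)$. With $Y=(x_1,x_2)$ and $w=(1+x_1)^2-1$ we get
$$g=\pm\dd w\,\dd x_2,\qquad L=-x_2\Id-2w\,\partial_w\otimes\dd x_2 .$$
This corresponds to the form (C4) of \cite{AB}.

\item Let $g=H\,\dd x\,\dd y$, where $H=1+e^{-1/(xy)}$ for $x,y>0$ and $H=1$ elsewhere. The field $X=x\partial_x-y\partial_y$ is Killing, so $L=g(X,X)\Id-X\otimes X$ is compatible with $g$. Its eigenvalues are $0$ and $\lambda=-xyH$. We have $g(\Lambda,\Lambda)=-\lambda$ for $x,y<0$, but $g(\Lambda,\Lambda)>-\lambda$ for $x,y>0$.

Here the core is of type (II) and $k=0$. Comparing the poles in \eqref{pre} shows that $\chi h(\Lambda,\Lambda)=\pm t^{l_1}f$ at $t=\lambda\neq0$. So $f$ takes different values on the two branches of $\{\lambda=t\}$ for $t<0$. Condition \eqref{f} therefore cannot be replaced by $f=f(t)$. The example also shows that the list in \cite{AB} does not become complete if its analytic functions are simply allowed to be smooth.
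\end{itemize}

\section{Summary}

Near any point, a smooth pair of geodesically equivalent metrics is given by $\bar g=|\det L|^{-1}gL^{-1}$, where $(g,L)$ is glued by \eqref{glue} from models \eqref{nf}, one for each eigenvalue of $L(\p)$. Every such formula with non-zero eigenvalues gives geodesically equivalent metrics.

To find the model of a factor, shift its eigenvalue to zero. As long as $\ker L$ has constant dimension at least two, pass to the quotient by $\ker L$. Each step contributes one free tensor $h_j$. The process ends in one of three ways.
\begin{itemize}
\item The quotient is a point. The core is of type (0), and $L$ is parallel on the factor.
\item The quotient operator is a Jordan block at $\p$. The core is of type (I) and is given by one function $\phi(t,y)$ satisfying \eqref{CR}. For $n=2$ this includes the series B of \cite{AB}.
\item The quotient operator has several Jordan blocks at $\p$, and its rank drops there. The core is of type (II). It is explicit up to one function $f$ satisfying \eqref{f}, which depends only on $t$ along each sheet of the spectrum. For $n=2$ this includes the series C of \cite{AB}.
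\end{itemize}
Different data may give isomorphic pairs; we do not determine when this happens.

\begin{thebibliography}{99}
\small

\bibitem{AhB} L. Ahlfors, L. Bers, \textit{Riemann's mapping theorem for variable metrics}, Ann. of Math. \textbf{72} (1960), 385--404.

\bibitem{A1} D. Akpan, \textit{From quadratic integrals to Nijenhuis operators: two-dimensional dictionary}, arXiv:2609.05103.

\bibitem{A2} D. Akpan, \textit{Singularities of separation coordinates}, arXiv:2611.02939.

\bibitem{AB} D. Akpan, A. Bolsinov, \textit{Beltrami problem in dimension two: local normal forms}, arXiv:2606.10751.

\bibitem{Bel} E. Beltrami, \textit{Risoluzione del problema: riportare i punti di una superficie sopra un piano in modo che le linee geodetiche vengano rappresentate da linee rette}, Ann. Mat. (1) \textbf{7} (1865), 185--204.

\bibitem{BKiM} A. V. Bolsinov, V. Kiosak, V. S. Matveev, \textit{A Fubini theorem for pseudo-Riemannian geodesically equivalent metrics}, J. London Math. Soc. \textbf{80} (2009), 341--356.

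\bibitem{BKM1} A. V. Bolsinov, A. Yu. Konyaev, V. S. Matveev, \textit{Nijenhuis geometry}, Adv. Math. \textbf{394} (2022), 108001.

\bibitem{BKM5} A. V. Bolsinov, A. Yu. Konyaev, V. S. Matveev, \textit{Applications of Nijenhuis geometry V: geodesic equivalence and finite-dimensional reductions of integrable quasilinear systems}, J. Nonlinear Sci. \textbf{34} (2024), 33.

\bibitem{BM0} A. V. Bolsinov, V. S. Matveev, \textit{Geometrical interpretation of Benenti systems}, J. Geom. Phys. \textbf{44} (2003), 489--506.

\bibitem{BMs} A. V. Bolsinov, V. S. Matveev, \textit{Splitting and gluing lemmas for geodesically equivalent pseudo-Riemannian metrics}, Trans. Amer. Math. Soc. \textbf{363} (2011), 4081--4107.

\bibitem{BM} A. V. Bolsinov, V. S. Matveev, \textit{Local normal forms for geodesically equivalent pseudo-Riemannian metrics}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6719--6749.

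\bibitem{BMF} A. V. Bolsinov, V. S. Matveev, A. T. Fomenko, \textit{Two-dimensional Riemannian metrics with integrable geodesic flows. Local and global geometry}, Sb. Math. \textbf{189} (1998), 1441--1466.

\bibitem{BMP} A. V. Bolsinov, V. S. Matveev, G. Pucacco, \textit{Normal forms for pseudo-Riemannian 2-dimensional metrics whose geodesic flows admit integrals quadratic in momenta}, J. Geom. Phys. \textbf{59} (2009), 1048--1062.

\bibitem{Bou} C. Boubel, \textit{The algebra of parallel endomorphisms of a germ of pseudo-Riemannian metric}, arXiv:1207.6544.

\bibitem{Dini} U. Dini, \textit{Sopra un problema che si presenta nella teoria generale delle rappresentazioni geografiche di una superficie su un'altra}, Ann. Mat. (2) \textbf{3} (1869), 269--293.

\bibitem{ES} C. J. Earle, A. Schatz, \textit{Teichm\"uller theory for surfaces with boundary}, J. Differential Geom. \textbf{4} (1970), 169--185.

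\bibitem{EM} M. Eastwood, V. S. Matveev, \textit{Metric connections in projective differential geometry}, IMA Vol. Math. Appl. \textbf{144} (2007), 339--351.

\bibitem{FG} K. J. Flood, A. R. Gover, \textit{Metrics in projective differential geometry: the geometry of solutions to the metrizability equation}, arXiv:1802.06329.

\bibitem{GM} A. R. Gover, V. S. Matveev, \textit{Projectively related metrics, Weyl nullity, and metric projectively invariant equations}, arXiv:1507.02375.

\bibitem{GS} P. G. Grinevich, P. M. Santini, \textit{Holomorphic eigenfunctions of the vector field associated with the dispersionless Kadomtsev--Petviashvili equation}, arXiv:1111.4446.

\bibitem{Kol} V. N. Kolokoltsov, \textit{Geodesic flows on two-dimensional manifolds with an additional first integral that is polynomial in the velocities}, Math. USSR-Izv. \textbf{21} (1983), 291--306.

\bibitem{LC} T. Levi-Civita, \textit{Sulle trasformazioni delle equazioni dinamiche}, Ann. Mat. (2) \textbf{24} (1896), 255--300.

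\bibitem{Mal} B. Malgrange, \textit{Ideals of differentiable functions}, Oxford University Press, 1966.

\bibitem{MMS} G. Manno, V. S. Matveev, F. Salis, \textit{Sophus Lie's problem on two-dimensional metrics with projective symmetries: completing the local classification}, arXiv:2609.05280.

\bibitem{MT} V. S. Matveev, P. J. Topalov, \textit{Trajectory equivalence and corresponding integrals}, Regul. Chaotic Dyn. \textbf{3} (1998), no. 2, 30--45.

\bibitem{St} S. Sternberg, \textit{Local contractions and a theorem of Poincar\'e}, Amer. J. Math. \textbf{79} (1957), 809--824.

\bibitem{Zak} I. Zakharevich, \textit{Nonlinear wave equation, nonlinear Riemann problem, and the twistor transform of Veronese webs}, arXiv:math-ph/0006001.

\end{thebibliography}
\end{document}
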